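\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\fp}{\mathfrak p}

\title{Multiplicity in the classical limit of nonlocal minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a closed three-manifold, nonlocal $s$-minimal surfaces with bounded energy and Morse index at most $\fp$ subconverge, as $s\uparrow1$, to minimal surfaces with integer multiplicities. This article determines what restricts these multiplicities. If a two-sided nondegenerate surface $\Sigma$ appears with multiplicity $N$, we show that it carries a smooth ordered solution of the D\'avila--del Pino--Wei system with $N$ components and index at most $\fp$. Conversely, every nondegenerate solution arises in this way. We deduce that stable nondegenerate limits have multiplicity one, that the index is lower semicontinuous when counted with multiplicity, and that $N\le\max\{1,C_\Sigma\,\fp^{1/3}\}$. The exponent $1/3$ is optimal.
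\end{abstract}

\tableofcontents

\section{Introduction}

Nonlocal minimal surfaces, introduced in \cite{CRS}, have recently become a tool for constructing classical minimal surfaces by min-max methods \cite{CFS2,CDSV,F}. One first finds critical points of the $s$-perimeter, and then lets $s\uparrow1$. As in any approximation scheme, several sheets may collapse onto the same limit. For the Allen--Cahn approximation, Chodosh and Mantoulidis \cite{CM} proved that, under index and energy bounds, this cannot happen along a two-sided nondegenerate minimal surface. The present work addresses the corresponding problem for the nonlocal approximation.

Let $(M,g)$ be a closed, connected three-manifold with heat kernel $H_M$. Up to a constant factor, the canonical $s$-perimeter of \cite{CFS1} is
\[
\Per_s(E)=\int_E\int_{E^c}K_s(p,q)\,dV_p\,dV_q,\qquad K_s(p,q)=\int_0^\infty H_M(p,q,t)\frac{dt}{t^{1+s/2}},\qquad s\in(0,1).
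\]

\begin{definition}
A set $E\subset M$ with $C^2$ boundary is \emph{$s$-minimal} if the first variation of $\Per_s$ vanishes along the flow of every smooth vector field. Its \emph{Morse index} is the largest dimension of a space of smooth vector fields on which the second variation is negative definite.
\end{definition}

The following result of Florit-Simon describes the classical limit.

\begin{theorem}[\textbf{Compactness}, {\cite[Theorem 1.4]{F}}]\label{compact}
Let $s_k\uparrow1$, and let $E_k$ be $s_k$-minimal sets with Morse index at most $\fp$ and $\sup_k(1-s_k)\Per_{s_k}(E_k)<\infty$. Along a subsequence, $\partial E_k$ converges in the varifold sense to $\sum_jN_j\Sigma_j$, where the $\Sigma_j$ are smooth, connected, disjoint minimal surfaces and the $N_j$ are positive integers. There is a finite set $P$ such that, near each point of $\Sigma_j\setminus P$, $\partial E_k$ converges in $C^{2,\alpha}$, for all $\alpha\in(0,1)$, as $N_j$ ordered normal graphs with separation of order at least $\sqrt{1-s_k}$. Moreover, $\sum_j\ind(\Sigma_j)\le\fp$.
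\end{theorem}

This leaves the integers $N_j$ undetermined. We will see that they are governed by an elliptic system on $\Sigma_j$.

Let $\Sigma$ be a closed, connected, embedded, two-sided minimal surface, with Jacobi operator $J=\Delta+V$, where $V=|A|^2+\mathrm{Ric}(\nu,\nu)$. It is \emph{nondegenerate} if $J$ is invertible. For $a\in\R^N$ with $a_1<\dots<a_N$, put
\[
F_i(a)=2\sum_{j\ne i}\frac{(-1)^{j-i}}{a_j-a_i},\qquad B(a)=-DF(a).
\]
The matrix $B(a)$ is symmetric, and
\begin{equation}\label{Bform}
\langle B(a)\phi,\phi\rangle=2\sum_{i<j}(-1)^{j-i+1}\frac{(\phi_j-\phi_i)^2}{(a_j-a_i)^2}.
\end{equation}

\begin{definition}[\textbf{D\'avila--del Pino--Wei system}]
An \emph{ordered solution} on $\Sigma$ is a smooth map $w:\Sigma\to\R^N$ such that
\begin{equation}\label{system}
w_1<\dots<w_N,\qquad Jw_i=F_i(w)\quad\text{for }i=1,\dots,N.
\end{equation}
We call it \emph{nondegenerate} if $J+B(w)$ is invertible, and we write $\ind(w)$ for the index of
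\[
Q_w(\phi)=\int_\Sigma|\nabla\phi|^2-V|\phi|^2-\langle B(w)\phi,\phi\rangle,\qquad\phi:\Sigma\to\R^N.
\]
\end{definition}

Our main results are the next two theorems.

\begin{theorem}[\textbf{Structure of the limit}]\label{structure}
In Theorem \ref{compact}, let $\mathcal J$ be the set of $j$ for which $\Sigma_j$ is two-sided and nondegenerate. Along a further subsequence, for each $j\in\mathcal J$ the heights of the $N_j$ sheets, divided by $\sqrt{1-s_k}$, converge in $C^1_{\rm loc}(\Sigma_j\setminus P)$ to an ordered solution $w^j$ defined on all of $\Sigma_j$. Moreover,
\[
\sum_{j\in\mathcal J}\ind(w^j)\le\fp .
\]
\end{theorem}

\begin{theorem}[\textbf{Multiplicity bounds}]\label{bounds}
Every ordered solution satisfies $\ind(w)\ge N\ind(\Sigma)$. If $N\ge2$, then $\Sigma$ is unstable and $\ind(w)\ge c_\Sigma N^3$, where $c_\Sigma>0$ depends only on $\Sigma$ and $g$. Consequently, for $j\in\mathcal J$ in Theorem \ref{structure}:
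\begin{itemize}
\item[(i)] if $\Sigma_j$ is stable, then $N_j=1$;
\item[(ii)] $\sum_{j\in\mathcal J}N_j\ind(\Sigma_j)\le\fp$, and in particular $N_j=1$ if $\fp\le1$;
\item[(iii)] $N_j\le\max\{1,C_{\Sigma_j}\fp^{1/3}\}$.
\end{itemize}
\end{theorem}

If $g$ is bumpy and $H_2(M;\mathbb Z_2)=0$, then $\mathcal J$ contains every component. The theorems apply in particular to the min-max surfaces of \cite{CFS2,F}.

The necessary condition in Theorem \ref{structure} is also sufficient, up to degeneracy of the solution.

\begin{theorem}[\textbf{Converse}]\label{converse}
Let $w$ be a nondegenerate ordered solution on $\Sigma$. If $N$ is odd, assume that $\Sigma$ separates $M$. For every $s$ close to $1$ there is an $s$-minimal set of Morse index $\ind(w)$ whose boundary consists of the $N$ normal graphs of $\sqrt{1-s}\,w_s$. Here $w_s$ is smooth and $w_s\to w$ in $C^{2,1/4}$ as $s\uparrow1$.
\end{theorem}

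\begin{corollary}[\textbf{Optimality}]\label{optimal}
Let $\Sigma$ be the equator $\{x_4=0\}$ of the ellipsoid $\{x_1^2+x_2^2+x_3^2+x_4^2/L^2=1\}$. For all but countably many $L$, $\Sigma$ is nondegenerate and, for every $N$, $N\Sigma$ is a limit as in Theorem \ref{compact} with $\fp\le C_LN^3$. If $L^2>1+30N^2$, one can take $\fp=N$. Thus (ii) and the exponent in (iii) are optimal.
\end{corollary}

The Euclidean version of \eqref{system} first appeared in work of D\'avila, del Pino and Wei \cite{DdPW}, who perturbed its radial solutions to construct $s$-minimal surfaces in $\R^3$ for $s$ close to $1$. Our construction follows their perturbative approach. Chan, Dipierro, Serra and Valdinoci \cite{CDSV} derived the system for stable sheets in $\R^3$ at distance of order $\sqrt{1-s}$, and stressed the role of multiplicity for min-max constructions. Dipierro, Serra, Tsiamis and Valdinoci \cite{DSTV} used it to analyse stable cones up to dimension eight. Strictly stable minimal hypersurfaces in a Euclidean ball are approximated by $s$-minimal ones in \cite{DDSV}. For the Allen--Cahn equation, clustering interfaces were constructed in \cite{dPKWY}; by \cite{CM}, their index cannot stay bounded.

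Theorem \ref{structure} requires two global facts: all sheets stay within $O(\sqrt{1-s})$ of $\Sigma$, and the limit solution does not pinch at $P$. Theorem \ref{bounds} rests on the positivity of the alternating form \eqref{Bform}, which we obtain from Cauchy's determinant.

\subsection{Overview of the estimates}

\begin{center}
\begin{tabular}{|c|c|c|}
\hline
& $s$-minimal sets & Limit system\\ \hline
One sheet & Proposition \ref{one} & Jacobi operator $J$\\ \hline
Interaction of sheets & Proposition \ref{two} & Lemmas \ref{convex}, \ref{partial}\\ \hline
Second variation & Lemma \ref{local} & Section \ref{secindex}\\ \hline
Behaviour near $P$ & Lemma \ref{height} & Lemma \ref{remove}\\ \hline
\end{tabular}
\end{center}

\section{The nonlocal mean curvature on a closed manifold $(M,g)$}

Throughout, $s\in[3/4,1)$, $\sigma=1-s$ and $\ep=\sqrt\sigma$. Constants are independent of $s$.

\subsection{Heat kernel and boundary integral representations}

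Write $d$ for the distance and $D=d^2/2$. We need the following expansion both on $M$ and on $\Sigma$.

\begin{lemma}\label{kernel}
Let $H$ be the heat kernel of a closed connected manifold of dimension $m\in\{2,3\}$, and define $\gamma$ by $m+2\gamma=3+s$. Then
\[
-\int_0^\infty\nabla_qH(p,q,t)\frac{dt}{t^\gamma}=A_{m,s}X_s(p,q),\qquad A_{m,s}=(4\pi)^{-m/2}\,2^{2+s}\,\Gamma\big(\tfrac{3+s}2\big),
\]
where $X_s$ has uniformly bounded derivatives away from the diagonal. Near the diagonal, $X_s=d^{-3-s}\nabla_qD+Y_s$, and in any chart
\begin{equation}\label{Y}
|\partial_p^j\partial_y^l\,Y_s(p,p+y)|\le C_{j,l}\,|y|^{-1-l}.
\end{equation}
\end{lemma}

\begin{proof}
We use the short-time expansion \cite[Theorem 2.30]{BGV}. For $t\le1$, up to an error $O(t)$ in any prescribed $C^l$ norm, $H$ vanishes away from the diagonal and near it equals a finite sum
\[
(4\pi t)^{-m/2}e^{-D/2t}\sum_it^ia_i(p,q),\qquad a_i\text{ smooth},\quad a_0=1+O(d^2).
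\]
Derivatives of $D(p,p+y)$ in $p$ are $O(|y|^2)$. Hence the $\partial_p^j\partial_y^l$ derivatives of
\[
-\nabla_qH-(2t)^{-1}(4\pi t)^{-m/2}e^{-D/2t}\nabla_qD
\]
are bounded by $Ct^{(1-m-l)/2}e^{-d^2/8t}+Ct$. Integrating this bound against $t^{-\gamma}$ over $(0,1)$ gives $Cd^{-s-l}$. For $t\ge1$, $\nabla_qH$ and its derivatives decay exponentially, so these times contribute a smooth term. The explicit term, integrated over $(0,\infty)$, gives $A_{m,s}d^{-3-s}\nabla_qD$.
\end{proof}

Let $E\subset M$ have $C^2$ boundary and outer normal $\nu$. Put $u_E=\chi_{E^c}-\chi_E$, and let $P_t$ be the heat semigroup. For $p\in\partial E$, the divergence theorem gives
\[
\partial_tP_tu_E(p)=-2\int_{\partial E}\langle\nabla_qH_M,\nu\rangle.
\]
This is $O(t^{-1/2})$ as $t\downarrow0$, because $\langle\nabla_qD,\nu\rangle=O(d^2)$ on $\partial E$. Since $P_tu_E(p)\to0$, we get $P_tu_E(p)=O(\sqrt t)$. Integrating by parts in $t$, we can define the \emph{nonlocal mean curvature} by either of the expressions
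\begin{equation}\label{Hs}
\cH_s[E](p):=\frac{2\sigma}\pi\int_{\partial E}\langle X_s(p,\cdot),\nu\rangle=\kappa_s\int_0^\infty P_tu_E(p)\frac{dt}{t^{1+s/2}},\qquad\kappa_s=\frac{s\sigma}{2\pi A_{3,s}}.
\end{equation}
The Euclidean form of this boundary integral is well known, see for instance \cite{CFW}. The same bound on $P_tu_E$ allows us to differentiate $\Per_s(E)=\int_0^\infty t^{-1-s/2}\int_EP_t\chi_{E^c}\,dV\,dt$ under the integral. The first variation along a vector field $Z$ is therefore
\begin{equation}\label{firstvar}
\kappa_s^{-1}\int_{\partial E}\cH_s[E]\,\langle Z,\nu\rangle .
\end{equation}
Moreover, if $p\in\partial E\cap\partial G$ and $u_E\ge u_G$ near $p$, then
\begin{equation}\label{compare}
\cH_s[E](p)-\cH_s[G](p)=\kappa_s\int_MK_s(p,q)(u_E-u_G)(q)\,dV_q .
\end{equation}
Recall that $K_s$ and its derivatives are uniformly bounded away from the diagonal.

\subsection{Estimates for graphs}

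Fix $\Sigma$, with Fermi coordinates $(x,z)\in\Sigma\times(-z_0,z_0)$ and volume element $\jmath(x,z)\,dx\,dz$. Let $\Gamma_v$ be the graph of a small function $v$, with upward normal $\nu$ and classical mean curvature $\cM[v]$. Thus $\cM[0]=0$ and $D\cM[0]=-J$. Define
\[
I_s(v,v')(x)=\frac{2\sigma}\pi\int_{\Gamma_{v'}}\big\langle X_s\big((x,v(x)),\cdot\big),\nu\big\rangle,\qquad T_s(v)=I_s(v,v).
\]
If $\partial E$ consists of the graphs of $v_1<\dots<v_N$, then
\begin{equation}\label{sum}
\pm\cH_s[E](x,v_i(x))=T_s(v_i)(x)+\sum_{j\ne i}(-1)^{j-i}I_s(v_i,v_j)(x),
\end{equation}
with the sign $+$ when the outer normal of $\Gamma_{v_i}$ points upward. Put
\[
\cX_s=C^{2,1/2-\sigma}(\Sigma),\qquad\cY=C^{1/2}(\Sigma),\qquad L_s=(-\Delta)^{(1+s)/2}.
\]

\begin{proposition}[\textbf{One sheet}]\label{one}
There is $\delta_0>0$ with the following properties.
\begin{itemize}
\item[(a)] $T_s$ is a smooth map from $\{\|v\|_{\cX_s}<\delta_0\}$ to $\cY$. Its derivatives of each order are bounded uniformly in $s$.
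\item[(b)] If $\|v\|_{C^{2,1/4}}<\delta_0$, then $|T_s(v)-\cM[v]|\le C\sigma$ and $|DT_s(v)\phi-D\cM[v]\phi|\le C\sigma\|\phi\|_{C^{2,1/4}}$.
\item[(c)] $\|T_s(0)\|_\cY+\|DT_s(0)-(L_s-V)\|_{\cX_s\to\cY}\le C\sigma$.
\end{itemize}
\end{proposition}

\begin{proposition}[\textbf{Two sheets}]\label{two}
Let $h=v'-v$ satisfy $|h|\ge c_0\ep$, and let $\delta=\|v\|_{C^2}+\|v'\|_{C^2}<\delta_0$. With constants depending on $c_0$,
\[
\Big|I_s(v,v')-\frac{2\sigma}h\Big|\le C(\delta\ep+\sigma|\log\sigma|),\qquad
\Big|DI_s(v,v')(\phi,\phi')+\frac{2\sigma(\phi'-\phi)}{h^2}\Big|\le C(\delta+\ep)\|(\phi,\phi')\|_{C^2}.
\]
Moreover, on bounded subsets of $C^2\times C^2$ where $|w'-w|\ge c_0$, the map
\[
(w,w')\mapsto\ep^{-1}I_s(\ep w,\ep w')-\frac2{w'-w}\in C^{0,1}(\Sigma)
\]
is smooth, and it is $O(\ep|\log\sigma|)$ together with its first derivative.
\end{proposition}

Part (b) is a Riemannian form of estimates in \cite{CV,CDSV,F}. Both proofs use the following notation.

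Using local orthonormal frames, write $e(x,\xi)=\exp_x\xi$ for $\xi=r\theta\in\R^2$. Let $\chi(r)$ be a cutoff supported in a small interval $[0,r_0]$ and equal to $1$ near $0$. In $I_s$, the part of the integral weighted by $1-\chi$ has a smooth kernel. It is $O(\sigma)$, with all its derivatives, as a map from $C^2\times C^2$ to $C^{0,1}$. For the rest we use the coordinates $(\xi,z)$ and the quantities
\[
a=v(x),\qquad h=v'(x)-v(x),\qquad\tau=\frac{v'(e(x,\xi))-v'(x)}r,\qquad\zeta=\nabla_\xi\big[v'(e(x,\xi))\big].
\]
These depend linearly on $(v,v')$, and their Lipschitz norms in $x$ are at most $C\delta$, uniformly in $\xi$.

The displacement from $p=(x,a)$ to $q\in\Gamma_{v'}$ is $y=(\xi,h+r\tau)$. We have $\nabla_qD=y+O(|y|^2)$ and $d^2=|y|^2+O((|a|+|y|)|y|^2)$, with smooth remainders. The flux form $\langle\cdot,\nu\rangle\,dA$ equals $dz-\zeta\cdot d\xi$ times the volume density, which is $1+O(|\xi|+|z|)$. Thus the part of the integrand coming from $d^{-3-s}\nabla_qD$ is
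\begin{equation}\label{integrand}
\big(1+O(|a|+|y|)\big)\,\frac{h+r(\tau-\theta\cdot\zeta)+O(|y|^2)}{|y|^{3+s}}\,d\xi .
\end{equation}

\begin{proof}[Proof of Proposition \ref{one}]
Here $h=0$. Put $\rho=(\tau-\theta\cdot\zeta)/r$. By \eqref{integrand},
\begin{equation}\label{Trep}
T_s(v)=\frac2\pi\int_{S^1}\sigma\int_0^{r_0}(\mathfrak b\rho+\mathfrak c)\,\chi\,r^{\sigma-1}\,dr\,d\theta+\sigma R_s(v).
\end{equation}
The coefficients $\mathfrak b,\mathfrak c$ are smooth functions of $(s,x,\theta,r,a,\tau,\zeta)$, up to $s=1$, and $\mathfrak b=1$ when $r=a=\tau=0$. The term $R_s$ collects the far part and the contribution of $Y_s$. By \eqref{Y}, the integrand of the latter is $O(r^{-1})$ together with its derivatives in $(x,a,\tau,\zeta)$. So $R_s:C^2\to C^{0,1}$ is smooth with uniform bounds.

\textbf{Step 1.} Proof of (a). Let $\beta=1/2-\sigma$ and $\tilde v(r)=v(e(x,r\theta))$, so that $\rho=-r^{-2}\int_0^rt\,\tilde v''(t)\,dt$. As a function of $x$,
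\[
\|\rho\|_{C^\beta}\le C\|v\|_{\cX_s},\qquad\|\rho\|_{C^{0,1}}\le Cr^{\beta-1}\|v\|_{\cX_s}.
\]
The second bound holds because $\nabla_x\zeta$ is of class $C^\beta$ in $\xi$. Both bounds survive multiplication by Lipschitz functions. Every derivative of $\mathfrak b\rho+\mathfrak c$ with respect to $v$ is a sum of such products and of Lipschitz functions. Claim (a) follows, since for $\ell\le1$
\[
\sigma\int_0^1\min\{\ell^\beta,\ell r^{\beta-1}\}\,r^{\sigma-1}\,dr\le C\ell^{\beta+\sigma}=C\ell^{1/2}.
\]

\textbf{Step 2.} Proof of (b). The quantities $\rho,\tau,\zeta$ differ by at most $Cr^{1/4}\|v\|_{C^{2,1/4}}$ from their values at $r=0$, namely $-\frac12\nabla^2v(\theta,\theta)$, $\theta\cdot\nabla v$ and $\nabla v$. Also, $\sigma\int\chi r^{\sigma-1}dr=1+O(\sigma)$. This proves (b) with $\cM$ replaced by
\[
T_1(v)=\frac2\pi\int_{S^1}(\mathfrak b\rho+\mathfrak c)\big|_{r=0,\,s=1}\,d\theta .
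\]
To identify $T_1$, take $v$ smooth and use geodesic polar coordinates on $\Gamma_v$. There $\langle\nabla_qD,\nu\rangle=\frac12A(\theta,\theta)r^2+O(r^3)$, with $A=\nabla\nu$. Hence $T_s(v)\to\frac1\pi\int_{S^1}A(\theta,\theta)\,d\theta=\cM[v]$, and $T_1=\cM$.

\textbf{Step 3.} Proof of (c). In \eqref{Trep} and its derivative at $v=0$, replace the coefficients, as well as $\tau$ and $\zeta$, by their values at $r=0$, $s=1$. The errors in the integrand are $O(r^{1/4}+\sigma)$ in $C^{0,1}$, so they contribute $O(\sigma)$. Thus $T_s(0)=O(\sigma)$ in $\cY$. Likewise, up to an operator of norm $O(\sigma)$, $DT_s(0)$ is the sum of
\[
M_sv=\frac{2\sigma}\pi\int_0^{r_0}\chi\,r^{-2-s}\int_{S^1}\big(\tilde v(r)-\tilde v(0)-r\tilde v'(r)\big)\,d\theta\,dr
\]
and of a first order differential operator independent of $s$. Since $M_sv\to-\Delta v$ pointwise, (b) shows that the first order operator is multiplication by $-V$.

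It remains to compare $M_s$ with $L_s$. Put $\Lambda_sv=-\sigma\int_0^{r_0}\chi r^{-1-s}\int_{S^1}\tilde v'\,d\theta\,dr$. The inner integral is $O(r)$, and integration by parts gives
\[
M_s=\frac{2s}{\pi(1+s)}\Lambda_s+O(\sigma).
\]
On the other hand,
\[
L_sv(x)=\frac1{\Gamma(\sigma/2)}\int_0^\infty\int_\Sigma\langle\nabla H_\Sigma(x,\cdot,t),\nabla v\rangle\frac{dt}{t^{(1+s)/2}}.
\]
Apply Lemma \ref{kernel} on $\Sigma$, integrating the leading radial term in $\theta$ first. We get
\[
L_s=\frac{A_{2,s}}{\sigma\Gamma(\sigma/2)}\Lambda_s+O(\sigma).
\]
Both coefficients equal $1/\pi+O(\sigma)$, both errors are $O(\sigma)$ from $C^2$ to $C^{0,1}$, and $M_s:\cX_s\to\cY$ is uniformly bounded by Step 1. This proves (c).
\end{proof}

\begin{proof}[Proof of Proposition \ref{two}]
Write $(r,h)=\varrho(\cos\vartheta,\sin\vartheta)$, so that $|y|$ is comparable to $\varrho$. Then \eqref{integrand} is $\varrho^{-2-s}$ times a smooth function of $(x,\theta,\vartheta,\varrho,a,\tau,\zeta)$, which equals $\sin\vartheta$ when $\varrho=a=\tau=\zeta=0$. Including $Y_s$, the integrand is thus $h\varrho^{-3-s}+G(x,\xi,h,a,\tau,\zeta)$, where
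\begin{equation}\label{G}
|\partial_x^j\partial_h^lG|\le C(\varrho+|a|+|\tau|+|\zeta|)\varrho^{-2-s-l},\qquad
|\partial_x^j\partial_h^l\partial_{(a,\tau,\zeta)}^iG|\le C\varrho^{-2-s-l}.
\end{equation}
Up to a smooth bounded function of $h$,
\[
\frac2\pi\int\chi\,h\varrho^{-3-s}\,d\xi=\frac4{1+s}\operatorname{sgn}(h)|h|^{-s},
\]
and $|h|^{-s}=|h|^{-1}(1+O(\sigma|\log\sigma|))$. The first two estimates now follow from \eqref{G} and
\[
\int\chi\varrho^{-1-s}d\xi\le C|\log\sigma|,\qquad\int\varrho^{-2-s}d\xi\le C|h|^{-s},\qquad\int\varrho^{-3-s}d\xi\le C|h|^{-1-s}.
\]
For the last claim, $h,a,\tau,\zeta$ are $\ep$ times uniformly Lipschitz functions of $x$, and $\ep\le C\varrho$. By \eqref{G}, $G$ and all its derivatives in $(x,h/\ep,a/\ep,\tau/\ep,\zeta/\ep)$ are $O(\varrho^{-1-s})$. So $G$ contributes $O(\ep|\log\sigma|)$ in the stated sense.
\end{proof}

\section{The limit system}

\subsection{Properties of the interaction}

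Write $d_i=a_{i+1}-a_i$ for the gaps, with $d_0=d_N=\infty$, and set
\[
\mathcal E(a)=2\sum_{i<j}(-1)^{j-i}\log(a_j-a_i).
\]
Then $F=-\nabla\mathcal E$ and $B=\nabla^2\mathcal E$.

\begin{lemma}[\textbf{Convexity}]\label{convex}
Let $\omega_i=(1+d_i/d_{i-1})^{-1}(1+d_i/d_{i+1})^{-1}d_i^{-2}$. Then
\[
\langle B(a)\phi,\phi\rangle\ge2\sum_{i=1}^{N-1}\omega_i(\phi_{i+1}-\phi_i)^2,\qquad\sum_{i=1}^{N-1}\omega_i\ge\frac1{15}\sum_{i=1}^{N-1}d_i^{-2}.
\]
\end{lemma}

\begin{proof}
For the first inequality we may assume that $N$ is even. Otherwise, add a point $a_{N+1}$ with $\phi_{N+1}=0$ and send it to infinity. Put $x_i=a_{2i-1}$, $y_j=a_{2j}$ and $\mathsf C_{ij}=1/(y_j-x_i)$. Cauchy's determinant formula gives $\mathcal E=2\log|\det\mathsf C|$.

We first recall a classical fact about interlacing points. We have
\[
\prod_j(z-y_j)\Big/\prod_i(z-x_i)=1-\sum_i\frac{\alpha_i}{z-x_i},
\]
and interlacing gives $\alpha_i>0$. Taking $z=y_j$ yields $\sum_i\alpha_i\mathsf C_{ij}=1$. Subtracting two such identities yields $\sum_i\alpha_i\mathsf C_{ij}\mathsf C_{il}=0$ for $j\ne l$. Hence $\mathsf C$ becomes an orthogonal matrix $U$ after its rows and columns are multiplied by positive constants.

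Keep these constants fixed, and move $a$ to $a+t\phi$. At $t=0$ we have $U_{ij}'=-m_{ij}U_{ij}$ and $U_{ij}''=2m_{ij}^2U_{ij}$, where $m_{ij}=(\phi_{2j}-\phi_{2i-1})/(y_j-x_i)$. Since $\operatorname{tr}(S^2)\le\operatorname{tr}(S^TS)$ for every real matrix $S$,
\[
\tfrac12\langle B\phi,\phi\rangle=\operatorname{tr}(U^TU'')-\operatorname{tr}\big((U^TU')^2\big)\ge\sum_{i,j}U_{ij}^2m_{ij}^2 .
\]
We keep only the entries with $\{x_i,y_j\}=\{a_k,a_{k+1}\}$. By Cramer's rule and Cauchy's formula,
\[
U_{ij}^2=\mathsf C_{ij}(\mathsf C^{-1})_{ji}=\prod_{l\ne k,k+1}\Big(\frac{|a_l-a_{k+1}|}{|a_l-a_k|}\Big)^{(-1)^{l-k}}.
\]
For $l>k+1$ the ratios increase with $l$ and are less than $1$. Their alternating product is therefore at least the first ratio, $(1+d_k/d_{k+1})^{-1}$. Similarly, the factors with $l<k$ give at least $(1+d_k/d_{k-1})^{-1}$. This proves the first inequality.

For the second, call $j$ \emph{good} if $d_{j\pm1}\ge d_j/2$. In that case $\omega_j\ge d_j^{-2}/9$. Starting from any $i$, move to a neighbouring gap of less than half the size for as long as possible. We end at a good $j$ with $d_j\le2^{-|i-j|}d_i$. Hence $\sum_id_i^{-2}\le\frac53\sum_{j\text{ good}}d_j^{-2}$.
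\end{proof}

\begin{lemma}\label{partial}
We have $\sum_jF_j=0$, and $0<\sum_{j>i}F_j\le2/d_i$ for $1\le i<N$. If $d_i$ is a smallest gap, then $\sum_{j>i}F_j\ge2/(3d_i)$.
\end{lemma}

\begin{proof}
By antisymmetry, $\sum_jF_j=0$ and
\[
\sum_{j>i}F_j=2\sum_{l\le i<j}\frac{(-1)^{j-l+1}}{a_j-a_l}
=2\int_0^\infty e^{-td_i}\Big(\sum_{l\le i}(-1)^{i-l}e^{-t(a_i-a_l)}\Big)\Big(\sum_{j>i}(-1)^{j-i-1}e^{-t(a_j-a_{i+1})}\Big)dt .
\]
The two alternating sums lie in $[1-e^{-td_{i-1}},1]$ and $[1-e^{-td_{i+1}},1]$ respectively. The claims follow by integration.
\end{proof}

\subsection{Index estimates}\label{secindex}

We will use the following result of Grigor'yan, Nadirashvili and Sire \cite{GNS}. On a closed connected surface there is $c>0$ such that, for every bounded $W$ of any sign, $-\Delta-W$ has at least $c\int W$ negative eigenvalues.

\begin{proof}[Proof of Theorem \ref{bounds}]
Since $B\ge0$, the form $Q_w$ is negative on maps whose components lie in the negative space of $-J$. Thus $\ind(w)\ge N\ind(\Sigma)$. Assume from now on that $N\ge2$, and let $d_i=w_{i+1}-w_i$.

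\textbf{Step 1.} We show that $\Sigma$ is unstable and that
\begin{equation}\label{cubic}
\int_\Sigma\sum_id_i^{-2}\ge cN^3 .
\end{equation}
Let $\bar w=\frac1N\sum_jw_j$, and define
\[
S_i=\sum_{j>i}(w_j-\bar w)=\sum_{k=1}^{N-1}\frac{\min(i,k)\,(N-\max(i,k))}N\,d_k>0 .
\]
Lemma \ref{partial} gives $0<JS_i\le2/d_i$. In particular $\int S_iJS_i>0$, so the first eigenvalue $-\mu$ of $-J$ is negative. Let $\varphi$ be a first eigenfunction. Integrating by parts and completing the square,
\begin{equation}\label{picone}
\mu\int\varphi^2=\int V\varphi^2-|\nabla\varphi|^2\le\int\varphi^2\frac{JS_i}{S_i}\le2\int\frac{\varphi^2}{S_id_i}.
\end{equation}
Let $\mathcal I$ be the set of integers in $[N/4,3N/4]$, so that $|\mathcal I|\ge N/4$. For $i\in\mathcal I$,
\[
S_i\ge\frac N{16}\sum_{k\in\mathcal I}d_k\ge\frac{N|\mathcal I|^2}{16}\Big(\sum_{k\in\mathcal I}d_k^{-1}\Big)^{-1}.
\]
By Cauchy--Schwarz, $\sum_{i\in\mathcal I}(S_id_i)^{-1}\le16(N|\mathcal I|)^{-1}\sum_id_i^{-2}$. Summing \eqref{picone} over $\mathcal I$ gives
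\[
\int\varphi^2\sum_id_i^{-2}\ge\frac{\mu N^3}{512}\int\varphi^2,
\]
which implies \eqref{cubic}.

\textbf{Step 2.} By Lemma \ref{convex} and \eqref{cubic}, we have $\sum_{i\in\mathcal O}\int\omega_i\ge cN^3$, where $\mathcal O$ is either the set of odd or the set of even indices in $\{1,\dots,N-1\}$. Take $\phi_{i+1}=-\phi_i=\psi_i$ for $i\in\mathcal O$, and set the other components to zero. Lemma \ref{convex} gives
\[
Q_w(\phi)\le2\sum_{i\in\mathcal O}\int|\nabla\psi_i|^2-(V+4\omega_i)\psi_i^2 .
\]
Hence $\ind(w)\ge c\sum_{i\in\mathcal O}\int(V+4\omega_i)\ge cN^3-CN$ by \cite{GNS}. Since also $\ind(w)\ge N$, we obtain $\ind(w)\ge c_\Sigma N^3$. Statements (i)--(iii) follow by Theorem \ref{structure}.
\end{proof}

\subsection{Isolated singularities}

For the scalar equation $\Delta u=1/u$, lower bounds for stable solutions go back to Meadows \cite{Me}. For our system on a surface there is a short direct argument.

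\begin{lemma}\label{remove}
Let $w$ be a bounded smooth solution of \eqref{system} on $\Sigma\setminus P$, with $P$ finite. Suppose that $Q_w$ has finite index on $C_c^\infty(\Sigma\setminus P;\R^N)$. Then $w$ extends to an ordered solution on $\Sigma$ with the same index.
\end{lemma}

\begin{proof}
Let $q\in P$. There is a punctured disc around $q$ on which $Q_w\ge0$, since otherwise there would be infinitely many negative directions with disjoint supports. Testing there with $\phi_i=(-1)^i\psi$ and using \eqref{Bform}, we get
\[
\int\psi^2\sum_id_i^{-2}\le C\|\psi\|_{H^1}^2 .
\]
Logarithmic cutoffs and Fatou's lemma show that $\sum_id_i^{-2}$ is integrable near $q$. Hence $\Delta w\in L^2$ there. Being bounded, $w$ extends across $q$ as a $W^{2,2}$ function, which is continuous.

Suppose that $d_i(q)=0$. In isothermal coordinates centred at $q$, let $\bar d(r)$ be the mean of $d_i$ on the circle of radius $r$. Then $2\pi r\,\bar d'(r)=\int_{|x|<r}\Delta d_i=O(r)$, so $\bar d(r)\le Cr$. Jensen's inequality gives $\int d_i^{-2}\ge c\int_0dr/r=\infty$, a contradiction.

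Thus all gaps are positive at $q$, and $w$ is smooth by elliptic regularity. The index is unchanged because points have zero capacity.
\end{proof}

\section{The classical limit}

\subsection{Structure of the limit}

We work in the setting of Theorem \ref{compact}, and drop the subscript $k$ from $s,\sigma,\ep$. The proof of Theorem \ref{structure} needs three more lemmas.

\begin{lemma}\label{hausdorff}
$\partial E_k\to\bigcup_j\Sigma_j$ in the Hausdorff distance.
\end{lemma}

\begin{proof}
Fix $p\in\partial E_k$. Let $U$ be the Caffarelli--Silvestre extension of $u_{E_k}$ to $M\times(0,\infty)$, with extra variable $y$, and put
\[
\Phi(R)=R^{s-3}\int_{\widetilde B_R^+(p,0)}y^{1-s}|\nabla U|^2 .
\]
The monotonicity formula and the interpolation estimate in \cite[Theorem 3.4 and Lemma 3.15]{CFS1} give, for $r<R\le R_0(M)$,
\[
\Phi(r)\le C\Phi(R)\le C+\frac C\sigma\big(R^{-2}\operatorname{Area}(\partial E_k\cap B_{4R}(p))\big)^s .
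\]
As $r\downarrow0$, the rescalings of $U$ converge in the open upper half-space to the extension of a half-space. In polar coordinates $(\varrho,\vartheta)$ around its edge, this extension has gradient of length $c_s\varrho^{-1}\sin^{s-1}\vartheta$, with $c_s\ge c>0$. By Fatou's lemma,
\[
\liminf_{r\downarrow0}\Phi(r)\ge c\int_0^{1/2}\varrho^{-s}d\varrho\ge\frac c\sigma .
\]
Thus $\operatorname{Area}(\partial E_k\cap B_{4R}(p))\ge cR^2$ for large $k$. Together with varifold convergence, this proves the lemma.
\end{proof}

Fix a two-sided nondegenerate component $\Sigma$ of multiplicity $N$, and take $z_0$ so small that the closed tube $\{|z|\le z_0\}$ meets no other component. By Lemma \ref{hausdorff},
\[
h_k:=\max\{|z|:(x,z)\in\partial E_k,\ |z|<z_0\}\to0 .
\]
Over each compact $K\subset\Sigma\setminus P$, the part of $\partial E_k$ in the tube consists of the graphs of $v_1<\dots<v_N$. They tend to $0$ in $C^{2,1/4}$, and $v_{i+1}-v_i\ge c_K\ep$.

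\begin{lemma}\label{local}
Uniformly on $K$,
\begin{equation}\label{localeq}
\cM[v_i]+\ep F_i(v/\ep)=o(\ep).
\end{equation}
Given $\phi\in C^\infty(\Sigma;\R^N)$ supported in $K$, let $Z_\phi$ be a smooth vector field equal to $\phi_i(x)\partial_z$ near the $i$-th sheet, and supported over $K$ close to $\Sigma$. Then $\kappa_s$ times the second variation of $\Per_s$ along $Z_\phi$ equals
\[
Q_{v/\ep}(\phi)+o(1)\|\phi\|_{C^3}^2 .
\]
\end{lemma}

\begin{proof}
Take $\eta\in C_c^\infty(\Sigma\setminus P;[0,1])$ equal to $1$ near $K$, and put $\hat v_i=\eta v_i+(1-\eta)i\ep$. These functions are defined on all of $\Sigma$, tend to $0$ in $C^{2,1/4}$, and have gaps at least $c\ep$. Their graphs, together with $\{z=z_0/2\}$ if $N$ is odd, bound a set $G$. After passing to the complement of $G$ if necessary, $G=E_k$ in a fixed neighbourhood of $K\times\{0\}$.

By \eqref{compare}, $\cH_s[E_k]-\cH_s[G]=O(\sigma)$ on the sheets over $K$. The same bound holds for the derivative of this difference when the sheets move to $v_i+t\phi_i$. The extra surface $\{z=z_0/2\}$ also contributes $O(\sigma)$, together with its derivative. Now \eqref{sum} and Propositions \ref{one}(b) and \ref{two} give \eqref{localeq}. They also give, along the flow of $Z_\phi$,
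\[
\frac d{dt}\Big|_{t=0}(\pm\cH_s)(x,v_i+t\phi_i)=-J\phi_i-(B(v/\ep)\phi)_i+o(1)\|\phi\|_{C^3}.
\]
Differentiate \eqref{firstvar} in $t$, and use that $\cH_s=0$ at $t=0$ and $\jmath(x,v_i)\to1$. This proves the second claim.
\end{proof}

The next proof adapts a barrier argument used for classical minimal surfaces in \cite{Sh}.

\begin{lemma}[\textbf{Height estimate}]\label{height}
$h_k\le C\ep$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} We show that the height does not concentrate at $P$. Around $q\in P\cap\Sigma$, take concentric discs $\Omega'\Subset\Omega$ whose closures contain no other point of $P$. Let $R$ be the radius of $\Omega$, and put $\psi=2-d_\Sigma(q,\cdot)^2/R^2$. If $R$ is small, then $1\le\psi\le2$ and $J\psi\le-1$ on $\overline\Omega$. Extend $\psi$ smoothly to $\Sigma$.

Let $t$ be the maximum of $z/\psi(x)$ on the part of $\partial E_k$ in the tube over $\overline\Omega$. Suppose that $t>0$ and that it is attained at a point $p$ over $\Omega'$. Passing to the complement if necessary, the region of the tube above $\Gamma_{t\psi}$ and over $\Omega$ lies in $E_k^c$. The set $G=\{-z_0/2<z<t\psi(x)\}$ then satisfies $u_{E_k}\ge u_G$ in a ball of fixed radius around $p$. By \eqref{compare} and Proposition \ref{one}(b),
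\[
0=\cH_s[E_k](p)\ge T_s(t\psi)-C\sigma\ge\cM[t\psi]-C\sigma\ge t-Ct^2-C\sigma .
\]
Since $t\le h_k\to0$, we get $t\le C\sigma$. The same argument applies from below. Therefore the height of $\partial E_k$ over $\Omega$ is at most
\begin{equation}\label{noconc}
2\max_i\max_{\overline\Omega\setminus\Omega'}|v_i|+C\sigma .
\end{equation}

\textbf{Step 2.} Suppose that $h_k/\ep\to\infty$ along a subsequence. By \eqref{localeq} and the separation of the sheets, $\cM[v_i]=O(\ep)$ locally in $\Sigma\setminus P$. We can write $\cM[v_i]=-J_{k,i}v_i$, where $J_{k,i}$ is a linear operator whose coefficients converge locally uniformly to those of $J$.

By interior $W^{2,q}$ estimates, $v_i/h_k$ subconverges in $C^1_{\rm loc}(\Sigma\setminus P)$ to a bounded solution of $Jf=0$. It extends across $P$, and so it vanishes by nondegeneracy. Together with \eqref{noconc}, this gives $h_k=o(h_k)$, a contradiction.
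\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
Fix $j\in\mathcal J$. By Lemma \ref{height}, $v/\ep$ is bounded. By \eqref{localeq} and the same $W^{2,q}$ estimates, it subconverges in $C^1_{\rm loc}(\Sigma_j\setminus P)$. The limit $w^j$ is bounded, has positive gaps, and solves \eqref{system} on $\Sigma_j\setminus P$.

For each $j\in\mathcal J$, take a finite-dimensional subspace of $C_c^\infty(\Sigma_j\setminus P;\R^{N_j})$ on which $Q_{w^j}$ is negative definite. For each $k$, choose the fields $Z_\phi$ linearly in $\phi$. Moving the sheets near one component changes $\cH_s$ near another at rate $O(\sigma)$, by \eqref{compare}. So Lemma \ref{local} shows that, for large $k$, the second variation is negative definite on the direct sum of these spaces. Their dimensions therefore add up to at most $\fp$. Lemma \ref{remove} concludes the proof.
\end{proof}

\subsection{Construction of $s$-minimal surfaces from the limit system}

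We first record the linear theory. The spaces $\cX_s$ and $\cY$ now consist of $\R^N$-valued maps.

\begin{lemma}\label{linear}
Let $\cP$ be a smooth symmetric matrix field on $\Sigma$, and let $s$ be close to $1$.
\begin{itemize}
\item[(a)] If $-\Delta-\cP$ is invertible, then $(L_s-\cP)^{-1}:\cY\to\cX_s$ is uniformly bounded. It converges to $(-\Delta-\cP)^{-1}$ in the operator norm on $\cY$.
\item[(b)] There is $\Lambda_0$ such that $(L_s-\cP+\Lambda)^{-1}:\cY\to\cX_s$ is bounded uniformly in $s$ and in $\Lambda\ge\Lambda_0$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Pi$ denote the mean over $\Sigma$, and let $P_t$ be the heat semigroup of $\Sigma$. It is uniformly bounded on $\cY$, converges exponentially to $\Pi$, and satisfies $\|f-P_tf\|_\infty\le Ct^{1/4}\|f\|_\cY$. We have
\[
(-\Delta)^{\sigma/2}f=\frac{\sigma/2}{\Gamma(1-\sigma/2)}\int_0^\infty(f-P_tf)\frac{dt}{t^{1+\sigma/2}}.
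\]
Split the integral at $t=d(x,x')^2$ to estimate differences of values at $x$ and $x'$, and at $t=1$ to estimate the values themselves. This gives
\[
\|(-\Delta)^{\sigma/2}f\|_{C^{1/2-\sigma}}\le C\|f\|_\cY,\qquad\|(-\Delta)^{\sigma/2}f-(f-\Pi f)\|_\infty\le C\sigma\|f\|_\cY .
\]
By the classical estimates for $\Delta$, the operator $\mathcal S_s=(L_s+\Pi)^{-1}=(-\Delta)^{-1}(-\Delta)^{\sigma/2}+\Pi$ is uniformly bounded from $\cY$ to $\cX_s$. It also converges to $(-\Delta+\Pi)^{-1}$ in norm on $\cY$. Claim (a) follows from
\[
L_s-\cP=\big(1-(\cP+\Pi)\mathcal S_s\big)(L_s+\Pi).
\]
By subordination, $e^{-tL_s}$ is an average of the operators $P_{t'}$. Hence $\|(L_s+\Lambda)^{-1}\|_{\cY\to\cY}\le C/\Lambda$, and the same holds for $L_s-\cP+\Lambda$ when $\Lambda$ is large. Applying $\mathcal S_s$ to the equation gives (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{converse}]
For $\hat w$ near $w$, the graphs of $\ep\hat w_i$ bound a set $E(\hat w)$. This is where we use that $\Sigma$ separates when $N$ is odd. By \eqref{sum}, $E(\hat w)$ is $s$-minimal if and only if
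\[
\cF_s(\hat w)_i:=\ep^{-1}\Big(T_s(\ep\hat w_i)+\sum_{j\ne i}(-1)^{j-i}I_s(\ep\hat w_i,\ep\hat w_j)\Big)=0\quad\text{for all }i .
\]

\textbf{Step 1.} Existence. By Propositions \ref{one} and \ref{two}, on a fixed small ball around $w$ in $\cX_s$,
\[
\cF_s(\hat w)=(L_s-V)\hat w+F(\hat w)+O(\ep|\log\sigma|)
\]
as maps into $\cY$, together with first derivatives. Since $w$ is smooth and $|\lambda^{(1+s)/2}-\lambda|\le C\sigma\lambda^2$ on the spectrum of $-\Delta$, we have $(L_s+\Delta)w=O(\sigma)$. Thus $\cF_s(w)=O(\ep|\log\sigma|)$.

Put $\cP=V+B(w)$. By Lemma \ref{linear}(a), $\hat w\mapsto\hat w-(L_s-\cP)^{-1}\cF_s(\hat w)$ is a contraction on a ball whose radius does not depend on $s$. So $\cF_s$ has a unique zero $w_s$ in this ball, and $\|w_s-w\|_{\cX_s}\le C\ep|\log\sigma|$.

\textbf{Step 2.} Smoothness. We use Angenent's parameter trick \cite{An}, with $s$ fixed. Let $\psi_t$ be the flow of a smooth vector field on $\Sigma$. Extend $(x,z)\mapsto(\psi_t(x),z)$, for small $|z|$, to a flow $\Psi_t$ on $M$. Then $w_s\circ\psi_t$ is a zero of the operator $\cF_s^t$ associated with $\Psi_t^*g$.

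Keep the charts $e(x,\cdot)$ of the metric $g$. The coefficients in \eqref{Trep} and in the proof of Proposition \ref{two} then depend smoothly on $t$. The $t$-derivatives of the pulled-back remainder still satisfy \eqref{Y}, because $\Psi_t\times\Psi_t$ preserves the diagonal. So $\cF_s^t(\hat w)$ is smooth in $(t,\hat w)$.

For small $t$, $w_s\circ\psi_t$ lies in the ball of Step 1, where the zero of $\cF_s^t$ is still unique. By the implicit function theorem, $t\mapsto w_s\circ\psi_t\in\cX_s$ is smooth. As the vector field is arbitrary, $w_s$ is smooth.

\textbf{Step 3.} Morse index. Any smooth vector field moves the sheets through smooth graphs, and every smooth vertical velocity $\phi$ occurs. By \eqref{firstvar}, the second variation is a positive multiple of $\langle\mathcal A_s\phi,\phi\rangle_s$, where
\[
\mathcal A_s=D\cF_s(w_s)=L_s-\cP+o(1),\qquad\langle\phi,\phi'\rangle_s=\sum_i\int_\Sigma\phi_i\phi_i'\,\jmath(x,\ep w_{s,i})\,dx .
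\]
The operator $\mathcal A_s$ is symmetric for this product, since it represents the Hessian of $\Per_s(E(\cdot))$ at a critical point. On smooth maps the form converges to $Q_w$. Hence the index is at least $\ind(w)$.

For the reverse inequality, fix $\Lambda\ge\Lambda_0$ so large that $-\Delta-\cP+\Lambda>0$, and let $\mathcal T_s=(\mathcal A_s+\Lambda)^{-1}$. This operator is compact on $\cY$ and symmetric. It has no negative eigenvalues by Lemma \ref{linear}(b), and it converges in norm to $(-\Delta-\cP+\Lambda)^{-1}$ by Lemma \ref{linear}(a). Since $w$ is nondegenerate, $\mathcal T_s$ has exactly $\ind(w)$ eigenvalues larger than $1/\Lambda$ for $s$ close to $1$.

By a theorem of Lax \cite{La}, a compact operator on $\cY$ that is symmetric for a continuous inner product extends to a compact self-adjoint operator on the completion, with the same nonzero eigenvalues and eigenspaces. Writing $\phi=\mathcal T_sf$ and expanding in these eigenspaces,
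\[
\langle\mathcal A_s\phi,\phi\rangle_s=\sum_\mu\mu(1-\Lambda\mu)\|f_\mu\|_s^2 .
\]
This is nonnegative on a subspace of codimension $\ind(w)$, which concludes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{optimal}]
We use the separated ansatz of \cite{DdPW}. The equator is a totally geodesic unit sphere with $V=2/L^2$. If $a=F(a)$, then $w=V^{-1/2}a$ is an ordered solution. For $N=1$ take $a=0$.

For $N\ge2$ we obtain $a$ by minimizing $\frac12|a|^2+\mathcal E(a)$. Grouping consecutive terms in the alternating sums gives
\[
-\tfrac12\mathcal E(a)\le\log d_{N-1}+\sum_{i\le N-2}\log\frac{d_i}{d_i+d_{i+1}}+N\log^+(a_N-a_1).
\]
On sublevel sets, $a$ is therefore bounded and its gaps are bounded below. So a minimizer exists.

By homogeneity, $|a|^2=a\cdot F(a)=2\lfloor N/2\rfloor\le N$. Hence $\sum_{j>i}F_j(a)=\sum_{j>i}a_j\le N$, and Lemma \ref{partial} gives $\min_id_i\ge2/(3N)$. By \eqref{Bform} and Lemma \ref{convex}, the eigenvalues $b_1,\dots,b_N$ of $B(a)$ lie in $[0,30N^2]$. One of them is $0$, since $B(a)$ kills constant vectors.

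The linearized system splits into the operators $\Delta_{S^2}+2(1+b_l)/L^2$. Outside a countable set of values of $L$, they are invertible for all $l$ and $N$, and so is $J$. Each has at most $C_LN^2$ positive eigenvalues, so $\ind(w)\le C_LN^3$. If $L^2>1+30N^2$, each is invertible with exactly one positive eigenvalue, so $\ind(w)=N$ and $\ind(\Sigma)=1$.

Now apply Theorem \ref{converse}. The resulting sets have bounded area, so $(1-s)\Per_s$ is bounded by the usual interpolation inequality (see \cite{F}).
\end{proof}

\subsection{A note on the remaining cases}

Theorems \ref{structure} and \ref{converse} do not cover one-sided or degenerate minimal surfaces. They also do not decide whether a degenerate solution of \eqref{system} is realized. In higher dimensions, an analogue of Theorem \ref{structure} would need a version of Theorem \ref{compact} and a different proof of Lemma \ref{remove}. We make no claim in these cases.

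\end{document}
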